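\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}{Definition}[section]

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\din}{\delta^{\mathrm{in}}}
\newcommand{\dout}{\delta^{\mathrm{out}}}

\begin{document}

\title{On an Extension Theorem for Packing Dijoins and $T$-Joins}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study two problems of packing disjoint edge sets, each of which must meet every cut of a prescribed kind. A dijoin of a digraph is a set of arcs that meets every directed cut. Woodall's conjecture states that if every directed cut has at least $\tau$ arcs, then there are $\tau$ disjoint dijoins. Cornu\'ejols, Liu and Ravi \cite{CLR} found $\lfloor \tau/6\rfloor$ disjoint dijoins, and their theorem would give $\lfloor \tau/5\rfloor$ if Tutte's 5-flow conjecture were true. We prove unconditionally that there are $\lfloor \tau/4\rfloor$. For an undirected graph in which every $T$-cut has at least $\tau$ edges, DeVos and Seymour \cite{DS} found $\lfloor \tau/3\rfloor$ disjoint $T$-joins in general and $\lfloor \tau/2\rfloor$ under a parity assumption. We prove that $\lfloor \tau/2\rfloor$ holds in every graph. In particular, $4$ is the exact threshold for two disjoint $T$-joins. Both results come from an analogue, for real-valued flows, of the Extension Theorem that Lau \cite{Lau} and Zeng \cite{Zeng} use to pack Steiner forests.
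\end{abstract}

\section{Introduction}

Let $D=(V,A)$ be a digraph, with parallel arcs allowed. If no arc leaves a nonempty proper subset $U$ of $V$, then the set of arcs entering $U$ is called a \emph{dicut}. A \emph{dijoin} is a set of arcs that meets every dicut. The theorem of Lucchesi and Younger says that the minimum size of a dijoin equals the maximum number of disjoint dicuts; see \cite{Sch}. Woodall \cite{Woo} conjectured that the two roles can be exchanged: if every dicut has at least $\tau$ arcs, then there are $\tau$ disjoint dijoins. For decades it was not known whether any value of $\tau$ guarantees even three. Cornu\'ejols, Liu and Ravi \cite{CLR} showed that a nowhere-zero circular $q$-flow in the underlying graph yields $\lfloor\tau/q\rfloor$ disjoint dijoins. With Seymour's 6-flow theorem \cite{Sey} this gives $\lfloor\tau/6\rfloor$, which to our knowledge is the best general bound. Tutte's 5-flow conjecture would give $\lfloor\tau/5\rfloor$. No flow theorem for all bridgeless graphs can give more, because the Petersen graph has circular flow number $5$. Our first result passes this limit.

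\begin{theorem}\label{thm:dijoin}
If every dicut of a digraph $D$ has at least $4k$ arcs, then $D$ has $k$ disjoint dijoins.
\end{theorem}

By planar duality, a planar digraph with no directed cycle shorter than $4k$ therefore has $k$ disjoint feedback arc sets.

The second problem is undirected. Let $G=(V,E)$ be a multigraph and let $T\subseteq V$ be a set of \emph{terminals} of even size. A \emph{$T$-join} is a set of edges whose vertices of odd degree are exactly the terminals. A \emph{$T$-cut} is an edge cut with an odd number of terminals on each side. Every $T$-join meets every $T$-cut, so the minimum size $\tau$ of a $T$-cut bounds the number of disjoint $T$-joins. DeVos \cite{DeV} conjectured that there are always $2\tau/3-O(1)$ of them. DeVos and Seymour \cite{DS} proved the bound $\lfloor\tau/3\rfloor$, which is the best general bound we know of. They obtained $\lfloor\tau/2\rfloor$ when $G$ is Eulerian or $T$ is the set of vertices of odd degree. As in Steiner tree packing, the loss comes from non-terminals of degree three, which cannot be split off. We show that the parity assumption is unnecessary.

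\begin{theorem}\label{thm:tjoin}
If every $T$-cut of a multigraph $G$ has at least $2k$ edges, then $G$ has $k$ disjoint $T$-joins.
\end{theorem}

For $k=2$ this is sharp. In the Petersen graph with $T=V$ every $T$-cut has at least three edges, and two disjoint $T$-joins would be two disjoint perfect matchings, which do not exist.

We do not prove Woodall's conjecture or DeVos's conjecture. We prove, in a stronger form, the dijoin bound that was conditional on the 5-flow conjecture, and we close the gap between the two $T$-join bounds of DeVos and Seymour.

Our starting point is the method for packing Steiner forests developed by Chekuri and Shepherd \cite{CS}, Lau \cite{Lau} and Zeng \cite{Zeng}. One contracts a minimal side of a small cut, solves the contracted instance, and extends the solution into the contracted side. We run this method on a single real-valued flow in place of $k$ subgraphs, and we turn the flow into a packing only at the end. Vertices of degree three then cause no loss, because a real flow can be constructed in the graph with all edges doubled. This proves Theorem~\ref{thm:tjoin}. Theorem~\ref{thm:dijoin} uses the same Extension Theorem, together with a fractional spanning tree that leaves much of every dicut unused.

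\section{Preliminaries}

We first fix notation. Graphs are finite and may have parallel edges. Loops lie in no cut, so we discard them whenever they arise. Each undirected graph is given an arbitrary reference orientation. For $X\subseteq V$, we write $\din(X)$ and $\dout(X)$ for the sets of edges entering and leaving $X$, we write $\delta(X)$ for their union, and we let $d(X)=|\delta(X)|$. A graph is \emph{Eulerian} if all its degrees are even. Connectivity, components and bridges of a digraph refer to its underlying graph. For a vector $x$ and a set $Y$ of its coordinates, $x(Y)$ is the sum of $x$ over $Y$, and $\one_Y$ is the incidence vector of $Y$.

\begin{definition}
A \emph{flow} is any vector $f\in\R^E$. Its \emph{boundary} is the vector $\partial f\in\R^V$ given by $\partial f(v)=f(\din(v))-f(\dout(v))$.
\end{definition}

Summing over $X$ gives $\partial f(X)=f(\din(X))-f(\dout(X))$. We will use the integrality of network flows in the following form.

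\begin{theorem}[see \cite{Sch}]\label{thm:integral}
If $f$ is a flow with $\partial f\in\Z^V$, then there is an integral flow $g$ with $\partial g=\partial f$ and $\lfloor f_e\rfloor\le g_e\le\lceil f_e\rceil$ for every edge $e$.
\end{theorem}

The connectivity assumption in our Extension Theorem is the following.

\begin{definition}
A weighting $z\in\R_{\ge0}^E$ of a graph is \emph{partition-connected} if, for every partition $\mathcal P$ of the vertex set, the edges joining different parts have total weight at least $|\mathcal P|-1$.
\end{definition}

\begin{theorem}[Tutte and Nash-Williams, fractional form; see \cite{Sch}]\label{thm:tnw}
If $z$ is partition-connected, then there is a convex combination $q$ of incidence vectors of spanning trees with $q\le z$.
\end{theorem}

In \cite{Lau,Zeng}, a solution of the contracted instance labels the edges of a cut $\delta(C)$ with the names of $k$ subgraphs, and the labels must be continued inside $C$. Some labelings cannot be continued, as examples in \cite{DMP,Zeng} show. For this reason those proofs maintain a balancing condition at the contracted vertex. In our setting the cut carries real numbers, and we use the following notion.

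\begin{definition}
Let $\beta\in\R^V$ and $\emptyset\ne C\subseteq V$, and let $f$ be a flow that is specified on all edges except those of $G[C]$. We call $f$ \emph{balanced at $C$} if
\[
\beta(C)+f(\din(C))-f(\dout(C))\in\Z .
\]
An \emph{extension} of $f$ into $C$ is a choice of values on the edges of $G[C]$ for which $\beta(v)+\partial f(v)\in\Z$ for every $v\in C$.
\end{definition}

Being balanced is necessary for an extension to exist. It is also just the integrality requirement at the vertex obtained by contracting $C$, so an induction will supply it at no cost. When $C=V$, it says only that $\beta(V)\in\Z$.

\section{When the boundary is integral}

This section shows that both packing problems are solved once we have a suitable flow with integral boundary. The later sections construct these flows.

\begin{lemma}\label{lem:flow-tjoin}
Suppose that $f$ is a flow with $|f_e|\le 1/(2k)$ for every edge $e$, and that $\frac12\one_T+\partial f\in\Z^V$. Then there are $k$ disjoint $T$-joins.
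\end{lemma}

\begin{proof}
The vector $b=2\partial f$ is integral, and $b(v)$ is odd exactly when $v\in T$. The flow $2kf$ has values in $[-1,1]$ and boundary $kb$. By Theorem~\ref{thm:integral} there is a flow with values in $\{-1,0,1\}$ and the same boundary. After reversing the reference orientation of its negative edges, we have a set $F\subseteq E$ with $\partial\one_F=kb$.

The flow $\one_F/k$ has boundary $b$, so Theorem~\ref{thm:integral} gives $J_1\subseteq F$ with $\partial\one_{J_1}=b$. The set $F\setminus J_1$ has boundary $(k-1)b$. Repeating the argument produces disjoint sets $J_1,\dots,J_k$, each with boundary $b$. The degree of $v$ in $J_i$ has the parity of $b(v)$, so each $J_i$ is a $T$-join.
\end{proof}

For a digraph we use the given orientation. We call $U$ \emph{closed} if $\emptyset\ne U\ne V$ and $\dout(U)=\emptyset$, so that the dicuts are the sets $\delta(U)$ with $U$ closed. The next lemma follows the reduction in \cite{CLR}. It builds each dijoin from two rooted pieces, an idea that also appears in \cite{SV}.

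\begin{theorem}[Edmonds \cite{Edm}]\label{thm:edmonds}
If at least $k$ arcs enter every nonempty vertex set that avoids a vertex $r$, then there are $k$ arc-disjoint spanning arborescences directed away from $r$.
\end{theorem}

\begin{lemma}\label{lem:flow-dijoin}
Let $D=(V,A)$ be a digraph, let $r\in V$, and let $x\in[0,1]^A$ have integral boundary. Suppose that
\begin{enumerate}
\item $x(\delta(U))>k-1$ for every closed set $U$ with $r\notin U$, and
\item $(\one_A-x)(\delta(U))>k-1$ for every closed set $U$ with $r\in U$.
\end{enumerate}
Then $D$ has $k$ disjoint dijoins.
\end{lemma}

\begin{proof}
By Theorem~\ref{thm:integral} there is $F\subseteq A$ with $\partial\one_F=\partial x$. For closed $U$ we have $|F\cap\delta(U)|=\partial x(U)=x(\delta(U))$. Hence $\delta(U)$ contains at least $k$ arcs of $F$ if $r\notin U$, and at least $k$ arcs of $A\setminus F$ if $r\in U$.

Form a digraph from $F$ by adding $k$ reversed copies of every arc of $A$. Let $X$ be a nonempty set avoiding $r$. If $X$ is closed in $D$, then at least $k$ arcs of $F$ enter it, and otherwise at least $k$ reversed copies enter it. Take $k$ arborescences from Theorem~\ref{thm:edmonds}, and let $F_i$ be the set of arcs of $F$ in the $i$th one. No reversed copy enters a closed set, so $F_i$ meets $\delta(U)$ for every closed $U$ avoiding $r$.

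The same argument in the reverse of $D$ gives disjoint sets $F_1',\dots,F_k'\subseteq A\setminus F$, each of which meets $\delta(U)$ for every closed $U$ containing $r$. The sets $F_i\cup F_i'$ are disjoint dijoins.
\end{proof}

\section{The Extension Theorem and Its Proof}

\begin{theorem}[Extension Theorem]\label{thm:ext}
Let $G=(V,E)$ be a graph, let $\beta\in\R^V$, let $\emptyset\ne C\subseteq V$, and let $z$ be a partition-connected weighting of $G[C]$. Then every flow $f$ that is balanced at $C$ has an extension into $C$ with $|f_e|\le z_e/2$ for every edge $e$ of $G[C]$.
\end{theorem}

No bound on the prescribed values on $\delta(C)$ is needed. The case $|C|=1$ is trivial, so we assume $|C|\ge2$. We write $H=G[C]$, and note that $H$ is connected because $z$ is partition-connected.

The proof has two parts. Part 1 turns $H$ into an electrical network whose random spanning tree has marginals at most $z$, up to a small error. Part 2 takes an extension of minimum energy in this network. Both ingredients are classical. Part 1 is the maximum entropy construction of Asadpour, Goemans, M\k{a}dry, Oveis Gharan and Saberi \cite{AGMOS}. Part 2 amounts to writing down inequalities for the Voronoi cell of a lattice associated with a graph; compare \cite{BHN}. Our claims of novelty concern Sections~\ref{sec:tjoin} and~\ref{sec:dijoin}, and we prove both parts here so that the paper is self-contained.

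\subsection{Part 1: Choosing the conductances}

Given conductances $c_e>0$, define an inner product on the flows of $H$ by $\langle g,h\rangle=\sum_e g_eh_e/c_e$. The \emph{effective resistance} of an edge $e$ is
\[
\rho(e)=\min\{\langle g,g\rangle:\ \partial g=\partial\one_{\{e\}}\}.
\]

\begin{theorem}[Kirchhoff; see \cite{LP}]\label{thm:kirchhoff}
If a spanning tree $B$ of $H$ is chosen with probability proportional to $\prod_{e\in B}c_e$, then $\Pr[e\in B]=c_e\rho(e)$ for every edge $e$.
\end{theorem}

\begin{lemma}\label{lem:conductances}
For every $\varepsilon>0$ there are conductances with $c_e\rho(e)\le z_e+\varepsilon$ for every edge $e$ of $H$.
\end{lemma}

\begin{proof}
Take $q\le z$ from Theorem~\ref{thm:tnw}. For $\gamma\in\R^{E(H)}$ let
\[
\Phi(\gamma)=\log\sum_B \exp(\gamma(B))-\sum_e q_e\gamma_e ,
\]
where $B$ ranges over the spanning trees of $H$. Since $\sum_e q_e\gamma_e\le\max_B\gamma(B)$, we have $\Phi\ge0$. By Theorem~\ref{thm:kirchhoff}, the partial derivative of $\Phi$ in $\gamma_e$ is $c_e\rho(e)-q_e$, where $c_e=\exp(\gamma_e)$.

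For $\eta>0$, let $\gamma$ minimize $\Phi(\gamma)+\eta\|\gamma\|_2^2$. Then $\eta\|\gamma\|_2^2\le\Phi(0)$ and $\nabla\Phi(\gamma)=-2\eta\gamma$. Therefore $\|\nabla\Phi(\gamma)\|_2\le2\sqrt{\eta\,\Phi(0)}$, which is at most $\varepsilon$ when $\eta$ is small.
\end{proof}

\subsection{Part 2: An extension of minimum energy}

For $v\in C$, let $\beta'(v)$ be $\beta(v)$ plus the contribution of the prescribed edges to $\partial f(v)$. The extensions of $f$ are the members of
\[
\mathcal E=\{h\in\R^{E(H)}:\ \beta'+\partial h\in\Z^C\},
\]
which is a topologically closed set. Since $f$ is balanced, $\beta'(C)$ is an integer, and so some $b\in\Z^C$ has $b(C)=\beta'(C)$. The vector $b-\beta'$ sums to zero, so it is the boundary of a flow on a spanning tree of $H$. Thus $\mathcal E$ is nonempty.

\begin{lemma}\label{lem:energy}
For any conductances, there is $h\in\mathcal E$ with $|h_e|\le c_e\rho(e)/2$ for every edge $e$ of $H$.
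\end{lemma}

\begin{proof}
Choose $h\in\mathcal E$ minimizing $\langle h,h\rangle$. If $\partial s=0$, then $h+ts\in\mathcal E$ for all real $t$, and hence $\langle h,s\rangle=0$.

Fix an edge $e$, and let $g$ attain the minimum in the definition of $\rho(e)$. Applying the last remark to $s=g-\one_{\{e\}}$ gives $\langle h,g\rangle=h_e/c_e$. The boundary of $g$ is integral, so $h+g$ and $h-g$ both belong to $\mathcal E$. Neither has smaller energy than $h$, which means that $2|\langle h,g\rangle|\le\langle g,g\rangle=\rho(e)$. This is the claimed bound.
\end{proof}

By Lemmas~\ref{lem:conductances} and~\ref{lem:energy}, for every $\varepsilon>0$ some $h\in\mathcal E$ satisfies $|h_e|\le(z_e+\varepsilon)/2$ for all $e$. As $\varepsilon$ tends to zero these flows have a limit point, which lies in $\mathcal E$ and satisfies $|h_e|\le z_e/2$. This proves Theorem~\ref{thm:ext}.

\section{$T$-Join Packing}\label{sec:tjoin}

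We begin with Eulerian graphs, where non-terminals can be removed. To \emph{split off} two edges $uw$ and $wv$ at $w$ is to replace them by one edge $uv$.

\begin{theorem}[Mader \cite{Mad}, Eulerian case]\label{thm:mader}
Let $w$ be a non-isolated vertex of a loopless Eulerian graph. Then some pair of edges can be split off at $w$ without changing the maximum number of edge-disjoint paths between any two vertices other than $w$.
\end{theorem}

The following standard observation shows that such a splitting also preserves a lower bound on the size of $T$-cuts.

\begin{lemma}\label{lem:classes}
Suppose that every $T$-cut has at least $\lambda$ edges, and let $|X\cap T|$ be odd. Then there are terminals $s\in X$ and $t\notin X$ that are joined by $\lambda$ edge-disjoint paths.
\end{lemma}

\begin{proof}
Take a Gomory--Hu tree of the graph (see \cite{Sch}) and delete its edges of weight less than $\lambda$. The cut defined by a deleted edge is too small to be a $T$-cut, so both of its sides contain an even number of terminals. Each remaining component is obtained from $V$ by removing disjoint sides of such cuts, and so it also contains an even number of terminals. Since $|X\cap T|$ is odd, some component has a terminal $s\in X$ and a terminal $t\notin X$. All tree edges between $s$ and $t$ have weight at least $\lambda$, and the claim follows.
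\end{proof}

The next proof is the contract-and-extend induction of \cite{CS,Lau,Zeng}, applied to flows.

\begin{lemma}\label{lem:eulerian}
Let $\lambda>0$, and let $G$ be an Eulerian graph in which every $T$-cut has at least $\lambda$ edges. Then there is a flow $f$ with $|f_e|\le1/\lambda$ for every edge $e$ and $\frac12\one_T+\partial f\in\Z^V$.
\end{lemma}

\begin{proof}
We use induction on $|V|+|E|$. If $T=\emptyset$, take $f=0$.

Suppose that there is a non-terminal $w$. If $w$ is isolated, delete it. Otherwise split off a pair $uw,wv$ as in Theorem~\ref{thm:mader}. The new graph is Eulerian, and its $T$-cuts have at least $\lambda$ edges by Lemma~\ref{lem:classes}. Take a flow in it by induction, and send the value of the new edge along the path $u,w,v$. If the new edge was a loop, use the value zero. This changes no boundary value, so we obtain the required flow in $G$.

We may now assume $T=V$. Let $C$ be an inclusion-minimal nonempty set with $d(C)<\lambda$. Such a set exists because $d(V)=0$. As $\delta(C)$ is not a $T$-cut, $|C|$ is even, and so $|C|\ge2$. Contract $C$ into a single non-terminal. The contracted graph is smaller and Eulerian, and its $(T\setminus C)$-cuts are $T$-cuts of $G$. Induction therefore gives values of $f$ on all edges outside $G[C]$, which satisfy the requirement at every vertex outside $C$. The boundary at the contracted vertex is an integer, and so is $|C|/2$. Hence $f$ is balanced at $C$ for $\beta=\frac12\one_T$.

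Consider a partition of $C$ into $p\ge2$ parts. Every part $P$ has $d(P)\ge\lambda$, by the minimality of $C$. The number of edges joining different parts is therefore
\[
\frac12\Big(\sum_P d(P)-d(C)\Big)\ge\frac{\lambda(p-1)}2 .
\]
So the constant weighting $2/\lambda$ of $G[C]$ is partition-connected. The Extension Theorem now extends $f$ into $C$ with values of absolute value at most $1/\lambda$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tjoin}]
Replace every edge of $G$ by two copies with the same reference orientation. The resulting graph is Eulerian and its $T$-cuts have at least $4k$ edges. Apply Lemma~\ref{lem:eulerian} with $\lambda=4k$, and give each edge of $G$ the sum of the values of its two copies. This flow satisfies the hypothesis of Lemma~\ref{lem:flow-tjoin}, so $G$ has $k$ disjoint $T$-joins.
\end{proof}

The $T$-joins that we found can be oriented so as to have a common boundary $b$. For packings of this kind the factor $1/2$ cannot be improved. Take the complete graph on $2m$ vertices with $T=V$, so that $\tau=2m-1$, and let $P=\{v:b(v)>0\}$. Every $b(v)$ is odd and $b(V)=0$, so $b(P)\ge\max(|P|,2m-|P|)$. Since $k\,b(P)\le d(P)=|P|(2m-|P|)$, we get $k\le m$.

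\section{Dijoin Packing}\label{sec:dijoin}

Theorem~\ref{thm:dijoin} says that the arcs can be colored with $k$ colors so that every dicut contains all the colors. Fix $k\ge1$, set $\tau=4k$, and suppose that $D=(V,A)$ is a counterexample with as few vertices as possible.

The argument has three parts. Part 1 shows that $D$ is 3-edge-connected. At that point the constant weighting $2/3$ is partition-connected, and using it in the Extension Theorem would recover the bound $\lfloor\tau/6\rfloor$. Part 2 finds a better weighting. A weight of $1/2$ is enough around any set that has two leaving arcs, so extra weight is needed only around sets with at most one leaving arc. We show that the extra weight can be placed where the dicuts have arcs to spare. Part 3 applies the Extension Theorem.

\subsection{Part 1: Removing small cuts}

\begin{lemma}\label{lem:three}
$D$ is 3-edge-connected.
\end{lemma}

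\begin{proof}
Suppose that $d(X)\le2$ for some nonempty proper subset $X$. Since $\tau\ge4$, this cut is not a dicut. It therefore consists of an arc $a=(p,v)$ entering $X$ and an arc $a'=(u,q)$ leaving $X$.

Contract $a'$. The dicuts of the contracted digraph are exactly the dicuts of $D$ that do not contain $a'$. By minimality, we can color $A-a'$ so that all of these contain every color. Give $a'$ the color of $a$.

Let $U$ be closed with $a'\in\delta(U)$, so that $q\in U$ and $u\notin U$. If $U\cap X\ne\emptyset$, let $U'=U\cap X$. This set is closed, because the only arc leaving $U$ or $X$ is $a'$, whose tail is not in $U$. If $U\cap X=\emptyset$, let $U'=U\cup X$. No arc leaves this set, and it is not $V$, since $v\notin U$ forces $p\notin U$. In both cases $\delta(U')$ is a dicut contained in $(\delta(U)-a')+a$, so it contains every color. As $a$ and $a'$ have the same color, $\delta(U)$ contains every color too. Thus $D$ is not a counterexample.
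\end{proof}

The next lemma is the source of the spare arcs.

\begin{lemma}\label{lem:bridges}
If $K$ is closed and $D[K]$ is connected with exactly $m$ bridges, then $d(K)\ge\tau+m$.
\end{lemma}

\begin{proof}
Deleting the bridges splits $D[K]$ into components $K_0,\dots,K_m$, which the bridges join into an oriented tree. Let $K_0$ be a sink of this tree. Then $K_0$ is closed in $D$, so $d(K_0)\ge\tau$. By Lemma~\ref{lem:three}, $d(K_i)\ge3$ for the other components. Hence $d(K)+2m=\sum_i d(K_i)\ge\tau+3m$.
\end{proof}

\subsection{Part 2: A weighting that spares the dicuts}

Fix a vertex $r$. Let $\mathcal U$ be the family of closed sets that avoid $r$, and let
\[
\mathcal X=\{X\subseteq V-r:\ X\ne\emptyset,\ |\dout(X)|\le1\}.
\]
Note that $\mathcal U\subseteq\mathcal X$. We call $R\subseteq A$ a \emph{cover} if every member of $\mathcal X$ is entered by an arc of $R$. By Lemma~\ref{lem:three}, $A$ itself is a cover. A family of sets is \emph{laminar} if any two of its members are disjoint or nested. We first deal with a laminar family of closed sets, using greedy deletion and witness sets in the manner of \cite{WGMV}.

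\begin{lemma}\label{lem:laminar}
For every laminar family $\mathcal L\subseteq\mathcal U$ there is a cover $R$ with $|\delta(U)\setminus R|\ge\tau-2$ for all $U\in\mathcal L$.
\end{lemma}

\begin{proof}
Let $\pi(v)$ be the number of members of $\mathcal L$ that contain $v$. Start with the cover $A$, and examine the arcs in nondecreasing order of the value of $\pi$ at their tails. Delete the examined arc whenever the remaining arcs still form a cover. Let $R$ be the final cover. Every $a\in R$ was kept because of some witness $X_a\in\mathcal X$ with the following two properties.
\begin{enumerate}
\item The arc $a$ is the only arc of $R$ that enters $X_a$.
\item Every other arc of $D$ that enters $X_a$ was examined before $a$.
\end{enumerate}

Fix $U\in\mathcal L$, let $K$ be the vertex set of a component of $D[U]$, and let $m$ be the number of bridges of $D[K]$. Then $K$ is closed and $\delta(K)\subseteq\delta(U)$. By Lemma~\ref{lem:bridges}, it suffices to prove $|R\cap\delta(K)|\le m+2$.

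Let $a\in R\cap\delta(K)$, and let $p\notin U$ be its tail. A member of $\mathcal L$ that contains $p$ is closed, so it contains the head of $a$, and by laminarity it strictly contains $U$. It follows that $\pi(p)<\pi(v)$ for every $v\in U$. Together with the second property, this gives
\begin{equation}\label{eq:tails}
\text{no arc entering $X_a$ has its tail in $K$.}
\end{equation}
We call $a$ \emph{full} if $K\subseteq X_a$, and \emph{partial} otherwise, and we count the two kinds separately.

\medskip
\emph{There are at most $m$ partial arcs.} Let $a$ be partial. The set $K\cap X_a$ contains the head of $a$, so it is a nonempty proper subset of $K$. By \eqref{eq:tails}, no arc of $D[K]$ enters it. At most one arc of $D[K]$ leaves it, since $X_a\in\mathcal X$. As $D[K]$ is connected, exactly one such arc $e_a$ exists. Thus $e_a$ is a bridge of $D[K]$, it is the only arc of $D$ leaving $X_a$, and $K\cap X_a$ is the component of $D[K]-e_a$ that contains the tail of $e_a$.

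Suppose that distinct partial arcs $a,b$ have $e_a=e_b$. No other arc can leave $X_a\cup X_b$, so this set belongs to $\mathcal X$. Some arc of $R$ enters it, and by the first property that arc is $a$ or $b$, say $a$. The head of $a$ lies in $K\cap X_a=K\cap X_b$, and its tail lies outside $X_b$. So $a$ enters $X_b$, contrary to the first property. The map $a\mapsto e_a$ is therefore injective.

\medskip
\emph{There are at most two full arcs.} Suppose that $a_1,a_2,a_3$ are distinct full arcs, with witnesses $X_1,X_2,X_3$. For $j\ne i$, the head of $a_i$ lies in $K\subseteq X_j$ and $a_i$ does not enter $X_j$, so its tail lies in $X_j$ as well. Let $W_j$ be the set of vertices that lie in at least $j$ of the three witnesses. Then both ends of each $a_i$ lie in $W_2\subseteq W_1$.

An arc that enters $W_1$ or $W_2$ must enter one of the witnesses. Hence no arc of $R$ enters $W_1$ or $W_2$. These sets are nonempty and avoid $r$, and $R$ is a cover, so each of them has at least two leaving arcs.

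On the other hand, consider an arc whose tail lies in $s$ witnesses and whose head lies in $t$ witnesses. It leaves exactly $\max(s-t,0)$ of the sets $W_j$, and at least that many of the sets $X_i$. Therefore
\[
4\le\sum_{j=1}^3|\dout(W_j)|\le\sum_{i=1}^3|\dout(X_i)|\le3,
\]
a contradiction.
\end{proof}

Uncrossing now gives one fractional cover that serves all of $\mathcal U$ at once.

\begin{lemma}\label{lem:fractional}
There is $w\in[0,1]^A$ such that $w(\din(X))\ge1$ for all $X\in\mathcal X$ and $(\one_A-w)(\delta(U))\ge\tau-2$ for all $U\in\mathcal U$.
\end{lemma}

\begin{proof}
We look for $w$ among the convex combinations of incidence vectors of covers, all of which satisfy the first condition. We may assume $\mathcal U\ne\emptyset$. By the minimax theorem, it suffices to find, for every probability distribution $\zeta$ on $\mathcal U$, a cover $R$ with
\[
\sum_{U\in\mathcal U}\zeta_U\,|\delta(U)\setminus R|\ge\tau-2 .
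\]
The left side depends on $\zeta$ only through the vector $\sum_U\zeta_U\one_{\delta(U)}$. Among the distributions that give this same vector, choose one that maximizes $\sum_U\zeta_U|U|^2$.

Suppose that two sets $U,W$ in its support intersect and are not nested. Then $U\cap W$ and $U\cup W$ belong to $\mathcal U$. For a closed set $Y$ and an arc $(u,v)$, the corresponding entry of $\one_{\delta(Y)}$ is $\one_Y(v)-\one_Y(u)$. Hence
\[
\one_{\delta(U)}+\one_{\delta(W)}=\one_{\delta(U\cap W)}+\one_{\delta(U\cup W)} .
\]
Moving a small equal mass from $U$ and $W$ to $U\cap W$ and $U\cup W$ thus preserves the vector, and it increases $\sum_U\zeta_U|U|^2$. This contradiction shows that the support is laminar, and Lemma~\ref{lem:laminar} supplies the cover.
\end{proof}

\begin{lemma}\label{lem:weighting}
There is $y\in[0,1]^A$ such that $\one_A-y$ is partition-connected and $y(\delta(U))\ge(\tau-3)/2$ for every closed set $U$ that avoids $r$.
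\end{lemma}

\begin{proof}
Take $w$ from Lemma~\ref{lem:fractional} and define
\[
w'=w+\frac{\one_A-w}{\tau-2},\qquad y=\frac{\one_A-w'}2=\frac{\tau-3}{2(\tau-2)}\,(\one_A-w).
\]
Then $y\in[0,1]^A$, and the bound on $y(\delta(U))$ is immediate.

We claim that $|\dout(X)|+w'(\din(X))\ge2$ for every nonempty $X\subseteq V-r$. This is clear if at least two arcs leave $X$. If exactly one arc leaves $X$, it follows from $w(\din(X))\ge1$. If no arc leaves $X$, then $X\in\mathcal U$, and each of the two terms defining $w'$ contributes at least $1$.

Now let $\mathcal P$ be a partition of $V$. An arc joining different parts leaves one part and enters one part. Since $\one_A-y=(\one_A+w')/2$, the total weight of these arcs is
\[
\frac12\sum_{X\in\mathcal P}\big(|\dout(X)|+w'(\din(X))\big)\ge|\mathcal P|-1,
\]
where we applied the claim to every part that avoids $r$.
\end{proof}

\subsection{Part 3: Constructing the dijoins}

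\begin{proof}[Proof of Theorem~\ref{thm:dijoin}]
Let $y^+$ be the vector given by Lemma~\ref{lem:weighting}. The reverse of $D$ has the same dicuts, so it is also a smallest counterexample, and the lemma gives a vector $y^-$ for it. The closed sets of the reverse digraph are the complements of the closed sets of $D$. Thus, for every closed set $U$ of $D$,
\[
y^+(\delta(U))\ge\frac{\tau-3}2\quad\text{if }r\notin U,
\qquad
y^-(\delta(U))\ge\frac{\tau-3}2\quad\text{if }r\in U .
\]
The weighting $z=\one_A-(y^++y^-)/2$ is the average of two partition-connected weightings, so it is partition-connected. Let $x^0=(y^++z)/2$, and note that $\one_A-x^0=(y^-+z)/2$.

Apply the Extension Theorem with $C=V$ and $\beta=\partial x^0$, which is allowed because $\beta(V)=0$. We obtain a flow $f$ with $|f_a|\le z_a/2$ for every arc $a$, such that $x=x^0+f$ has integral boundary. Moreover,
\[
x\ge\frac{y^+}2\ge0\qquad\text{and}\qquad\one_A-x\ge\frac{y^-}2\ge0 .
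\]
In particular $x\in[0,1]^A$. For a closed set $U$ we get $x(\delta(U))\ge(\tau-3)/4$ if $r\notin U$, and $(\one_A-x)(\delta(U))\ge(\tau-3)/4$ if $r\in U$. Since $(\tau-3)/4=k-3/4>k-1$, Lemma~\ref{lem:flow-dijoin} gives $k$ disjoint dijoins. This contradicts the choice of $D$ and completes the proof.
\end{proof}

\end{document}
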